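# Transition Functions, the Eight-Vertex Model, and the Ground State Energy of Integrable Spin Chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Baxter's formulae for the free energy of the eight-vertex model and for the ground state energy of the XYZ chain. We also prove the Bethe ansatz formula for the ground state energy of the integrable $SU(n)$ chain with spins in an arbitrary symmetric power. This includes the Takhtajan–Babujian chain of any spin and the Sutherland chain. The error in the energy is bounded independently of the length of the chain.

No Bethe roots are used. One inequality comes from the maximum principle. The opposite one comes from vector functions built with the tensor coordinates and transition functions of Tarasov and Varchenko.

## 1. Introduction

The subject of this paper is the ground state energy of spin chains attached to $R$-matrices. Let $V$ be a Hilbert space of dimension $D$, and let $\check R(u)\in\operatorname{End}(V\otimes V)$ be an $R$-matrix in braid form with $\check R(0)=1$. The Hamiltonian on $N+1$ sites is
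$$H_N=h_1+\dots+h_N,\qquad h=-\check R'(0),$$
where $h_j$ acts in the $j$-th pair of adjacent factors. Denote its lowest eigenvalue by $E_N$.

Baxter's elliptic $R$-matrix gives the XYZ chain, and the same $R$-matrix defines the eight-vertex model. The rational $R$-matrix on $V=S^k\mathbb C^n$ gives the Takhtajan–Babujian chain of spin $k/2$ for $n=2$ [Ta], [Ba], the Sutherland chain for $k=1$ [Su], and the Andrei–Johannesson chain in general [AJ].

Formulae for $e=\lim E_N/N$ and for the eight-vertex free energy have been known for over forty years, but their derivations rest on unproved assumptions. Baxter [B1], [B2], [B3] locates the zeros of certain entire functions in a low temperature limit and assumes that this picture persists. The inversion relation method [St] assumes an analytic continuation of the free energy. For higher spin one assumes the string hypothesis.

Proofs exist for the XXZ chain and the six-vertex model, where the relevant Bethe roots are real [YY], [K], [DKKMT]. The eight-vertex model has been treated on the free fermion locus [FW] and on the supersymmetric locus [HL]. Supersymmetry also gives the energy of the spin one chain [H]. We know of no proof for general eight-vertex weights, for spin greater than one, or for $n\ge3$.

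We treat all these cases. For the XYZ chain and for every $n$ and $k$ we show that
$$Ne-\gamma^{-1}\log D\ \le\ E_N\ \le\ Ne\qquad\text{for all }N,$$
where $e$ is the predicted value and $\gamma$ is the crossing parameter, see Theorems 3.5 and 4.4. Theorem 3.6 gives the largest eigenvalue of the eight-vertex transfer matrix up to a bounded factor. We make no claim about gaps, correlation functions, or the position of Bethe roots.

The lower bound for $E_N$ follows from the three lines theorem, and the difficulty is to show that it is sharp. Giving the first site the spectral parameter $iy$ deforms $-H_N$ to a family of Hermitian operators, and the three lines theorem bounds their top eigenvalues for every $y$. If the bound is attained on average over $y$, it is attained for all $y$. The average is controlled by a Wiener–Hopf index. It is therefore enough to produce one vector function which satisfies the $R$-matrix exchange relations, is holomorphic in the right domains, and decays fast enough.

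Here we use the idea of Tarasov and Varchenko [TV]. They regard the orderings of the tensor factors as coordinate systems on a single space, so that $R$-matrices become transition functions. This happens at two levels.

- On a hypergeometric space of polynomials, the transition functions are rational $R$-matrices. For the rational chains we write down one polynomial in that space and take its coordinates.
- On the space of solutions of the quantized Knizhnik–Zamolodchikov (qKZ) equation, the transition functions between asymptotic solutions are $R$-matrices of the next type. For the eight-vertex model we use this to carry a trigonometric vector function to an elliptic one with the same decay.

Several ingredients are known. Elliptic connection matrices of qKZ equations were found in [FR]. Theorem 3.11 is a finite-dimensional form of the twist of Frønsdal [Fr], [JKOS]. The function (3.8) is a version of the level one polynomial solution of [DZ]; see [FZ] for higher spin. The polynomial of Lemma 4.9 is a shuffle product with wheel conditions in the sense of [FO], modelled on the wave functions of [RR], [CGT]. Lemma 4.7 is a standard cyclicity criterion [T], [M]. The order of a section in Section 2 is a lower bound for a partial index in the sense of [GK], and our phase functions solve the inversion relations of [St].

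Constructions and statements occupy Sections 2–4. Section 5 works out the case of two sites. All proofs are collected in Section 6.

## 2. Monodromy matrices and phase functions

*Monodromy matrices*

Let $\check R(u)\in\operatorname{End}(V\otimes V)$ be meromorphic, holomorphic and unitary on the imaginary axis, with $\check R(0)=1$. We consider two cases.

- In the *periodic case*, $\check R$ has period $2\pi i$. Set $I=[0,2\pi]$ and $w=e^{-u}$.
- In the *rational case*, $\check R$ is rational and regular at infinity. Set $I=\mathbb R$ and $w=(1-u)/(1+u)$.

In both cases the right half-plane goes to the unit disc. The *monodromy matrix* is
$$L_N(u)=\check R_N(u)\cdots\check R_1(u)\in\operatorname{End}V^{\otimes(N+1)}.\tag{2.1}$$
The operator $L_N(iy)^{-1}L_N'(iy)$ is Hermitian for real $y$. Denote its largest eigenvalue by $\mu_N(y)$. Then $\mu_N(0)=-E_N$.

*Phase functions*

Let $P$ be the flip, and let a superscript $t$ denote transposition in the first tensor factor. A function $f$, meromorphic near the strip $0\le\operatorname{Re}u\le\gamma$, is a *phase function* if:

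a) $\check R/f$ is holomorphic and bounded in the closed strip;

b) $|f|=1$ on $\operatorname{Re}u=0$, and $(P\check R/f)^t$ is unitary on $\operatorname{Re}u=\gamma$.

Set
$$\rho(y)=\operatorname{Re}\frac{f'(iy)}{f(iy)},\qquad \operatorname{ind}f=\frac1{2\pi}\int_I\rho(y)\,dy,\tag{2.2}$$
and assume that the integral converges absolutely.

**(2.3) Lemma.** *In the strip we have $\|L_N(u)/f(u)^N\|\le D^{\operatorname{Re}u/\gamma}$. Moreover, $\mu_N(y)\le N\rho(y)+\gamma^{-1}\log D$.*

*Sections*

Let $L$ be a matrix function which is holomorphic near the circle $|w|=1$ and unitary on it. A *section of order $d$* of $L$ is a nonzero vector function $\Psi$, holomorphic in $|w|\le1$, such that $L\Psi$ continues holomorphically to $1\le|w|\le\infty$ and vanishes to order at least $d$ at $w=\infty$.

**(2.4) Lemma.** *If $L$ has a section of order $d$, then the largest eigenvalue $\mu(y)$ of $L^{-1}dL/du$ at $u=iy$ satisfies $\int_I\mu\,dy\ge2\pi d$.*

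**(2.5) Theorem.** *Let $f$ be a phase function. Assume that $\int_I\mu_N\,dy\ge2\pi d_N$ for infinitely many $N$, where $d_N/N\to\operatorname{ind}f$. Then for all $N\ge1$*
$$-N\rho(0)-\gamma^{-1}\log D\le E_N\le-N\rho(0),$$
*and $1\le\|L_N(u)/f(u)^N\|\le D$ for $0<\operatorname{Re}u<\gamma$.*

## 3. The eight-vertex model

*The elliptic $R$-matrix*

Let $V=\mathbb C^2$ with basis $\uparrow,\downarrow$. Fix real numbers $x=e^{-\gamma}$ and $p$ with $0<|p|<x<1$, and set
$$\theta(z)=\prod_{j\ge0}(1-p^{2j}z)(1-p^{2j+2}/z).$$
Define the weights by
$$a\pm b=w\,\frac{\theta(\mp x/w^2)}{\theta(\mp x)},\qquad c\pm d=\frac{\theta(\mp px/w^2)}{\theta(\mp px)},\qquad 
\mathbf R(w)=\begin{pmatrix}a&0&0&d\\0&b&c&0\\0&c&b&0\\d&0&0&a\end{pmatrix}.\tag{3.1}$$
This is Baxter's solution of the Yang–Baxter equation. Since $\theta(z)=\theta(p^2/z)=-z\theta(1/z)$, the substitution $w\mapsto x/w$ interchanges $a$ and $b$ and fixes $c$ and $d$. Set
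$$\nu(w)=w\,\theta(x^2/w^2)/\theta(x^2),\qquad \check R=P\mathbf R/\nu .$$

**(3.2) Lemma.** *The eigenvalues of $\check R$ on $\uparrow\uparrow\pm\downarrow\downarrow$ and on $\uparrow\downarrow\pm\downarrow\uparrow$ are, respectively,*
$$\alpha_\pm=\frac{\theta(\pm pxw)}{\theta(\pm px/w)},\qquad\beta_\pm=\frac{\theta(\pm xw)}{w\,\theta(\pm x/w)}.$$

Thus $\check R$ is unitary for $|w|=1$. The operator $h$ is diagonal in the same basis, so $H_N$ is an XYZ Hamiltonian. The eigenvalues of $h$ are $2\Theta(\pm px)$ and $2\Theta(\pm x)-1$, where $\Theta(z)=z\theta'(z)/\theta(z)$. Set
$$\log\kappa(w)=\sum_{j\ge1}\frac{(x^{2j}+p^{2j}x^{-2j})(1-w^{2j})(1-x^{2j}w^{-2j})}{j\,(1-p^{2j})(1+x^{2j})}.\tag{3.3}$$

**(3.4) Lemma.** *The function $f=\kappa/\nu$ is a phase function of index $1$, and*
$$\rho(y)=1+4\sum_{j\ge1}\frac{(x^{2j}-p^{2j})\cos2jy}{(1+x^{2j})(1-p^{2j})}.$$

**(3.5) Theorem.** *For the XYZ chain we have $Ne-\gamma^{-1}\log2\le E_N\le Ne$, where*
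$$e=-1-4\sum_{j\ge1}\frac{x^{2j}-p^{2j}}{(1+x^{2j})(1-p^{2j})}.$$

**(3.6) Theorem.** *Let $x<w<1$, and let the weights (3.1) be positive. Let $\Lambda_N$, $N\ge2$, be the largest eigenvalue of the transfer matrix $\operatorname{tr}_0\mathbf R_{0N}\cdots\mathbf R_{01}$. Then*
$$\tfrac12\min(a,b,c,d)\,\kappa(w)^{N-1}\le\Lambda_N\le4\,\kappa(w)^N .$$
*In particular, $N^{-1}\log\Lambda_N\to\log\kappa(w)$.*

*Remark.* These are Baxter's formulae. His nome is $p^2$ and his variable $z$ is $w^2/x$. By [B3, Chapter 10], the weights with $-x<p<0$ and $x<w<1$ exhaust the principal regime $a,b,d>0$, $c>a+b+d$, up to a common factor. The symmetries of the model carry any positive weights to the closure of that regime, and the same holds for the XYZ couplings. The free energy and the energy per site are continuous. Hence the theorems determine them for all values of the parameters.

*A trigonometric solution of the exchange relations*

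Let $\check R^0(w)$ be the six-vertex matrix obtained for $p=0$. It equals $1$ on $\uparrow\uparrow$ and $\downarrow\downarrow$, and it equals $(1\mp xw)/(w\mp x)$ on $\uparrow\downarrow\pm\downarrow\uparrow$. It satisfies the Yang–Baxter equation and $\check R^0(w)\check R^0(1/w)=1$.

Put $m=N+1$. For $\zeta=(\zeta_1,\dots,\zeta_m)$, let $\zeta^{(i)}$ be the point with $\zeta_i$ and $\zeta_{i+1}$ interchanged. The *exchange relations* are
$$\Psi(\zeta^{(i)})=\check R^0_i(\zeta_i/\zeta_{i+1})\,\Psi(\zeta),\qquad i=1,\dots,m-1.\tag{3.7}$$
By iteration they give $\Psi(\zeta^\sigma)=\check R^0_\sigma(\zeta)\Psi(\zeta)$ for every permutation $\sigma$. Here $\check R^0_\sigma$ is a product of factors $\check R^0(\zeta_a/\zeta_b)$ with $a<b$. Set
$$\Psi^0(\zeta)=\sum_{\sigma\in S_m}\check R^0_\sigma(\zeta)^{-1}\,\frac{X(\zeta^\sigma)}{\Delta(\zeta^\sigma)},\tag{3.8}$$
where
$$X=\prod_j\zeta_j^{\,j-1}\ \uparrow\downarrow\uparrow\downarrow\cdots,\qquad\Delta=\prod_{a<b}(\zeta_b^2-\zeta_a^2).$$

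**(3.9) Lemma.** *The function $\Psi^0$ is nonzero and satisfies (3.7). Its poles lie on the hyperplanes $\zeta_b=\pm x\zeta_a$, $a<b$. It is $O(\zeta_m^{-N})$ as $\zeta_m\to\infty$.*

*Asymptotic solutions and transition functions*

Let $R^0=P\check R^0$, and let $\sigma^x,\sigma^z$ be the Pauli matrices. Let $T_j$ multiply $\zeta_1,\dots,\zeta_j$ by $p$. For $j<m$ set
$$K_j(\zeta)=\sigma^x_1\cdots\sigma^x_j\prod_{a=1}^{j}\Bigl(R^0_{a,m}(p\zeta_a/\zeta_m)\cdots R^0_{a,j+1}(p\zeta_a/\zeta_{j+1})\Bigr),\tag{3.10}$$
with $a$ increasing from left to right. The system $\Phi(\zeta)=K_j(\zeta)\Phi(T_j\zeta)$ is the qKZ equation twisted by $\sigma^x$.

In the coordinates $w_j=\zeta_j/\zeta_{j+1}$, the asymptotic zone is a neighbourhood of the origin. The domain
$$\mathcal U=\{\,|w_a\cdots w_{b-1}|<x/|p|\ \text{ for all }a<b\,\}\subset\mathbb C^{m-1}$$
contains the closed unit polydisc. The function $G$ below is an asymptotic solution of this system, taken with the double step.

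**(3.11) Theorem.** *There is an invertible holomorphic matrix function $G$ on $\mathcal U$ such that*
$$G(\zeta^{(i)})^{-1}\,\check R^0_i(w_i)\,G(\zeta)=\check R_i(w_i)$$
*for all $i$, whenever $|w_1|=\dots=|w_{m-1}|=1$.*

## 4. The rational chains

*The rational $R$-matrix*

Let $n\ge2$ and $k\ge1$. Let $V=S^k\mathbb C^n$ be the space of homogeneous polynomials of degree $k$ in $x_1,\dots,x_n$, with the Fock scalar product, and let $E_{ab}=x_a\,\partial/\partial x_b$. Let $\Pi_j$ be the projector onto the component of $V\otimes V$ of highest weight $(2k-j,j)$. Set
$$\check R(u)=\sum_{j=0}^k\Pi_j\prod_{l=k-j+1}^{k}\frac{l+u}{l-u},\tag{4.1}$$
$$f(u)=g(u)\prod_{l=1}^k\frac{l+u}{l-u},\qquad g(u)=\frac{\Gamma(1+\frac un)\,\Gamma(1+\frac{k-u}n)}{\Gamma(1-\frac un)\,\Gamma(1+\frac{k+u}n)}.\tag{4.2}$$

**(4.3) Lemma.** *The function $f$ is a phase function with $\gamma=n/2$, and $\operatorname{ind}f=k(n-1)/n$.*

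**(4.4) Theorem.** *For the chain defined by (4.1) we have*
$$Ne-\frac2n\log\binom{n+k-1}{k}\le E_N\le Ne,\qquad e=\frac2n\Bigl(\psi\bigl(1+\tfrac kn\bigr)-\psi(1)\Bigr)-\sum_{l=1}^k\frac2l,$$
*where $\psi=\Gamma'/\Gamma$.*

*Example.* For $k=1$ we have $h=P-1$. Then $e=-2\log2$ for $n=2$, and $e=-\log3-\pi/(3\sqrt3)$ for $n=3$. For $n=k=2$ we have $2h=\mathbf S_1\mathbf S_2-(\mathbf S_1\mathbf S_2)^2$ and $2e=-4$.

*The hypergeometric space*

Let $\mathsf L_{ab}(t)=t\delta_{ab}+E_{ba}$. Denote by $M(z)$ the space $V^{\otimes m}$ with the action of the Yangian $Y(\mathfrak{gl}_n)$ given by
$$T(t)=\mathsf L^{(1)}(t-z_1)\cdots\mathsf L^{(m)}(t-z_m).$$
Let $v=x_1^k\otimes\dots\otimes x_1^k$, and let $B_b=T_{1b}$ for $b=2,\dots,n$. Let $M_\ell$ be the subspace of total degree $\ell$ in the variables $x_2,\dots,x_n$.

We use two facts from [KRS]; see also [M].

(i) The operator $\check R_i(z_i-z_{i+1})$ is a module map $M(z)\to M(z^{(i)})$. It fixes $v$.

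(ii) Embed $V$ in $U=(\mathbb C^n)^{\otimes k}$, and number the factors of $U\otimes U$ by $1,\dots,k,1',\dots,k'$. Let
$$Y(u)=\prod_{a,b=1}^k(u+a-b-P_{ab'}),$$
with $a$ decreasing and $b$ increasing from left to right. Then $Y(u)$ preserves $V\otimes U$ and $U\otimes V$. Its restriction to $V\otimes V$ is $P\check R(u)\prod_{a,b}(u+a-b-1)$.

Consider polynomials $F(t_1,\dots,t_\ell)$ with values in $(\mathbb C^{n-1})^{\otimes\ell}$ which satisfy
$$F(t)=\frac{(t_i-t_{i+1})P_{i,i+1}+1}{t_i-t_{i+1}+1}\,F(t^{(i)}),\qquad i=1,\dots,\ell-1.\tag{4.5}$$
The right hand sides define an action of $S_\ell$ on rational functions, and (4.5) says that $F$ is invariant.

We say that $F$ *vanishes on the string $y$* if $F=0$ whenever $k+1$ consecutive variables equal $y,y-1,\dots,y-k$. The *hypergeometric space* $\mathcal F(z)$ consists of the solutions of (4.5) which have degree less than $m$ in each variable and vanish on the strings $z_1,\dots,z_m$. It does not depend on the ordering of $z_1,\dots,z_m$.

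*Tensor coordinates*

For $\varphi\in M_\ell^*$ set
$$(\beta_z\varphi)(t)=\sum_{b_1,\dots,b_\ell}\varphi\bigl(B_{b_1}(t_1)\cdots B_{b_\ell}(t_\ell)v\bigr)\ e_{b_1}\otimes\dots\otimes e_{b_\ell},\tag{4.6}$$
where $e_2,\dots,e_n$ is the basis of $\mathbb C^{n-1}$. For $n=2$ these are the tensor coordinates of [TV, Lemma 4.6], with the denominators cleared.

**(4.7) Lemma.** *Assume that $z_i-z_j\notin\{1,\dots,k\}$ for $i<j$. Then the vectors $B_{b_1}(t_1)\cdots B_{b_\ell}(t_\ell)v$ span $M_\ell$, so $\beta_z$ is injective.*

**(4.8) Lemma.** *If $z_i-z_j\notin\mathbb Z$ for $i\ne j$, then $\beta_z$ is an isomorphism $M_\ell^*\to\mathcal F(z)$.*

From now on $m=N+1=nr$ with $r$ a positive integer, and $\ell=k(n-1)r$.

**(4.9) Lemma.** *There is a nonzero polynomial solution $F$ of (4.5) which has degree at most $m-2$ in each variable and vanishes on every string.*

This polynomial belongs to all the spaces $\mathcal F(z)$ at once. Let $\varphi(z)=\beta_z^{-1}F$ be its coordinates.

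**(4.10) Theorem.** *The rational function $\varphi(z)$ is regular and nonzero under the assumption of Lemma 4.7. It satisfies*
$$\varphi(z)=\varphi(z^{(i)})\circ\check R_i(z_i-z_{i+1}),$$
*and $\varphi(u,0,\dots,0)=O(u^{-\ell})$ as $u\to\infty$.*

## 5. The case of two sites

Let $N=1$, $n=2$, $k=1$. Then $\ell=1$ and $F=1$. We have
$$B_2(t)v=(t-z_1+1)\,x_1\otimes x_2+(t-z_2)\,x_2\otimes x_1 .$$
Hence $\varphi(z)$ is the antisymmetric functional divided by $1-z_1+z_2$. The pole of $\varphi(0,u)$ lies in the left half-plane, the pole of $\varphi(u,0)$ lies in the right half-plane, and both functions decay like $1/u$. This gives a section of order one. Lemma 2.4 is an equality here, since $\mu_1(y)=2/(1+y^2)$.

In the trigonometric case, formula (3.8) becomes
$$\Psi^0=\frac{\zeta_2\uparrow\downarrow+\,x\zeta_1\downarrow\uparrow}{\zeta_2^2-x^2\zeta_1^2}.$$

To pass to the elliptic case, write $R^0(w)=R^0(0)\tilde R(w)$. Both factors equal $1$ on $\uparrow\uparrow$ and $\downarrow\downarrow$. On $\uparrow\downarrow\pm\downarrow\uparrow$ they equal $-1/x$ and $(1\mp xw)/(1\mp w/x)$, respectively. Set $\hat R=\sigma^x_1\tilde R\,\sigma^x_1$ and
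$$\mathcal E(w)=\hat R(pw)\,\tilde R(p^2w)\,\hat R(p^3w)\,\tilde R(p^4w)\cdots.$$
The eigenvalue of $\mathcal E(w)$ on $\uparrow\uparrow\pm\downarrow\downarrow$ is the product of $(1\mp xp^jw)/(1\mp p^jw/x)$ over odd $j\ge1$. On $\uparrow\downarrow\pm\downarrow\uparrow$ it is the same product over even $j\ge2$. Comparing with Lemma 3.2 and the product for $\theta$, we get
$$\check R(w)=\mathcal E(1/w)^{-1}\,\check R^0(w)\,\mathcal E(w).\tag{5.1}$$
This is Theorem 3.11 for two sites. It is an analogue of the infinite product formula [TV, (6.5)].

## 6. The general case

*Proof of Lemma 2.3.* Number the sites $0,\dots,N$ and put $R=P\check R/f$. Up to a permutation of the factors, $L_N/f^N$ equals $R_{0N}\cdots R_{01}$. On $\operatorname{Re}u=0$ this operator is unitary.

On $\operatorname{Re}u=\gamma$, its transpose in the factor $0$ is the unitary operator $R_{01}^t\cdots R_{0N}^t$. So each of its $D^2$ blocks has norm at most $1$, and its norm is at most $D$. The three lines theorem gives the first claim.

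As $\varepsilon\to+0$ we have
$$\|L_N(\varepsilon+iy)\|=1+\varepsilon\mu_N(y)+O(\varepsilon^2),\qquad|f(\varepsilon+iy)|=1+\varepsilon\rho(y)+O(\varepsilon^2).\tag{6.1}$$
This gives the second claim. $\square$

*Proof of Lemma 2.4.* The form $L^{-1}dL$ does not depend on the coordinate, so we may take $w=e^{-u}$ with $u=s+iy$.

The functions $\Psi$ and $L\Psi$ have the same zeros on the unit circle. Dividing both by $w-w_0$ removes such a zero and raises the order at infinity. So we may assume that there are no such zeros.

Let $m_+(s)$ and $m_-(s)$ be the means over $y$ of $\log\|\Psi\|$ and $\log\|L\Psi\|$. The mean of a subharmonic function over a circle increases with the radius. Applying this to $\Psi$ in the variable $w$, we get $m_+'(0)\le0$. Applying it to $w^dL\Psi$ in the variable $1/w$, we get $m_-'(0)\ge d$. At $s=0$, unitarity gives
$$\partial_s\log\|L\Psi\|-\partial_s\log\|\Psi\|=\frac{\langle\Psi,L^{-1}L'\Psi\rangle}{\|\Psi\|^2}\le\mu(y),$$
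where $L'=dL/du$. It remains to average over $y$. $\square$

*Proof of Theorem 2.5.* By (2.1) we have $\|L_{N+M}\|\le\|L_N\|\,\|L_M\|$. By (6.1), the sequence $\mu_N(y)$ is therefore subadditive, and $\mu_N(y)/N$ converges to its infimum $\mu_\infty(y)$. Lemma 2.3 gives $\mu_\infty\le\rho$.

We also have $|\mu_N(y)|/N\le\|\check R'(iy)\|$, and the right hand side is integrable over $I$. The hypothesis and dominated convergence give $\int_I\mu_\infty\ge\int_I\rho$. Hence $\mu_\infty=\rho$ almost everywhere, and so $\mu_N\ge N\rho$ almost everywhere. Both sides are continuous, so $\mu_N\ge N\rho$ everywhere. At $y=0$, this and Lemma 2.3 give the bounds for $E_N$.

Suppose now that $\|L_N/f^N\|\le e^{-\delta}$ on a closed disc inside the strip, for some $N$ and some $\delta>0$. Let $\omega$ be the bounded harmonic function on the strip minus the disc which equals $1$ on the circle and $0$ on the two lines. By submultiplicativity, Lemma 2.3 and the maximum principle,
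$$\log\|L_{MN}/f^{MN}\|\le-M\delta\,\omega+\gamma^{-1}\operatorname{Re}u\,\log D .$$
Differentiating at $u=0$ along the real axis, we get
$$0\le\mu_{MN}(0)-MN\rho(0)\le-M\delta\,\partial_s\omega(0)+\gamma^{-1}\log D .$$
By Hopf's lemma $\partial_s\omega(0)>0$, so this fails for large $M$. $\square$

*Proof of Lemma 3.2.* Define $\tilde a,\tilde b,\tilde c,\tilde d$ by $\tilde a\pm\tilde d=\nu\alpha_\pm$ and $\tilde c\pm\tilde b=\nu\beta_\pm$. These functions are holomorphic for $w\neq0$, because
$$\theta(x^2/w^2)=\theta(x/w)\,\theta(-x/w)\,\theta(px/w)\,\theta(-px/w).$$
The functions $\tilde a,\tilde b$ are odd, and $\tilde c,\tilde d$ are even. From $\theta(p^2z)=-\theta(z)/z$ we obtain
$$\alpha_\pm(pw)=\mp\beta_\pm(w)/x,\qquad\beta_\pm(pw)=\mp\alpha_\pm(w)/x,\qquad\nu(pw)=-x^2\nu(w)/(pw^2).$$
Hence $\tilde a\pm\tilde b$ and $\tilde c\pm\tilde d$ solve the equation $q(pw)=\pm x\,q(w)/(pw^2)$.

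For a function of given parity, this equation determines the Laurent coefficients up to a common factor. The functions in (3.1) solve the same equations and have the same parities. All the functions in question equal $1$ at $w=1$, so the two sets coincide. $\square$

*Proof of Lemma 3.4.* The series (3.3) converges near the annulus $x\le|w|\le1$. So $\check R/f=P\mathbf R/\kappa$ is holomorphic there. The expansion
$$\log\theta(z)=-\sum_{j\ge1}\frac{z^j+p^{2j}z^{-j}}{j(1-p^{2j})},\qquad p^2<|z|<1,$$
shows that $|\kappa|=|\nu|$ on $|w|=1$. It also gives the formula for $\rho$, whose mean is $1$.

The matrix $\mathbf R^t$ is normal, with eigenvalues $a\pm c$ and $b\pm d$. For $|w|=x$, these equal $b\pm c$ and $a\pm d$ evaluated at the point $x/w$ of the unit circle. By Lemma 3.2 they all have modulus $|\nu(x/w)|=|\kappa(x/w)|=|\kappa(w)|$. $\square$

*Proof of Lemma 3.9.* Relations (3.7) hold by construction. The matrix $\check R^0(\zeta_b/\zeta_a)$ has polynomial entries divided by $\zeta_b^2-x^2\zeta_a^2$. So we only have to exclude poles of $\Psi^0$ at the zeros of $\Delta$.

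The function $Z=\Delta\Psi^0$ satisfies $Z(\zeta^{(i)})=-\check R^0_i(\zeta_i/\zeta_{i+1})Z(\zeta)$, and $\check R^0(1)=1$. Hence $Z$ vanishes at $\zeta_i=\zeta_{i+1}$. At a generic point of the hyperplane $\zeta_a=\zeta_b$, the two variables can be made adjacent by invertible exchanges, so $Z$ vanishes there too.

Next, $\check R^0(-w)=\sigma_2^z\check R^0(w)\sigma^z_1=\sigma_1^z\check R^0(w)\sigma^z_2$, and changing the sign of $\zeta_j$ multiplies $X$ by $\sigma_j^z$. So it multiplies $Z$ by $\sigma^z_j$ as well. Therefore $Z$ vanishes at $\zeta_a=-\zeta_b$.

The matrix $\check R^0(w)$ is bounded near $0$ and $\infty$. The vector $X$ has degree at most $N$ in each variable, and $\Delta$ has degree $2N$. This gives the decay.

Finally, put $\zeta_j=\tau^j$ and let $\tau\to\infty$. By the rearrangement inequality, the term $\sigma=\mathrm{id}$ in (3.8) dominates all the others. Thus $\Psi^0\ne0$. $\square$

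*Proof of Theorem 3.11.* The matrix $R^0(w)$ is holomorphic and invertible for $|w|<x$. So $K_j$ is holomorphic and invertible on $\mathcal U$. The map $T_j$ multiplies $w_j$ by $p$ and preserves $\mathcal U$.

**Step 1: flatness.** The operators $\Phi\mapsto K_j\cdot(\Phi\circ T_j)$ commute. Indeed, for $i<j$ split the sites into the groups $A=[1,i]$, $B=(i,j]$, $C=(j,m]$. Write $\sigma_A$ for the product of $\sigma^x$ over $A$. Write $R_{AB}(q)$ for the ordered product of the matrices $R^0_{ab}(q\zeta_a/\zeta_b)$ over $a\in A$, $b\in B$, and similarly for the other groups. Since $R^0$ commutes with $\sigma^x\otimes\sigma^x$,
$$K_i(\zeta)K_j(T_i\zeta)=\sigma_AR_{AC}(p)\,\sigma_A\sigma_B\;R_{AB}(p)R_{AC}(p^2)R_{BC}(p),$$
$$K_j(\zeta)K_i(T_j\zeta)=\sigma_AR_{AC}(p)\,\sigma_A\sigma_B\;R_{BC}(p)R_{AC}(p^2)R_{AB}(p).$$
These agree by the Yang–Baxter equation. The same equation gives
$$\check R_i^0(w_i)K_j(\zeta)=K_j(\zeta^{(i)})\check R^0_i(w_i),\qquad j\ne i.\tag{6.2}$$

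**Step 2: the asymptotic solution.** At $w_j=0$ we have $K_j=\sigma_{[1,j]}D_j$. Here $D_j$ is diagonal, and its entry is $-1/x$ raised to the number of pairs $a\le j<b$ with opposite spins. Hence
$$\sigma_{[1,j]}D_j\sigma_{[1,j]}=(-x)^{-j(m-j)}D_j^{-1}.$$
So the matrix $A_j(\zeta)=(-x)^{j(m-j)}K_j(\zeta)K_j(T_j\zeta)$ equals $1$ at $w_j=0$.

The operators $\Phi\mapsto A_j\cdot(\Phi\circ T_j^2)$ commute. Their product has the form $\Phi(w)\mapsto\mathcal A(w)\Phi(p^2w)$ with $\mathcal A(0)=1$. The infinite product
$$G_0(w)=\mathcal A(w)\mathcal A(p^2w)\mathcal A(p^4w)\cdots$$
converges to an invertible holomorphic function on $\mathcal U$. It is the only holomorphic fixed point of this product operator with value $1$ at the origin. By commutativity and uniqueness, $G_0=A_j\cdot(G_0\circ T_j^2)$ for every $j$.

**Step 3: the transition function.** Let $C=G_0(\zeta^{(i)})^{-1}\check R^0_i(w_i)G_0(\zeta)$. By (6.2), $C$ is invariant under $T_j^2$ for $j\ne i$. So it can be computed at the point where $w_j=0$ for all $j\ne i$.

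At that point $K_i=\sigma_{[1,i]}D_i\tilde R(pw_i)$, where $\tilde R$ acts in the sites $i,i+1$. Therefore
$$A_i=D_i^{-1}\hat R(pw_i)\,D_i\,\tilde R(p^2w_i).$$
The off-diagonal entries of $\hat R$ connect $\uparrow\uparrow$ with $\downarrow\downarrow$. The ratio of the entries of $D_i$ on two such states is $(-x)^{S'}$, where $S'$ is the sum of $\sigma^z$ over the other sites.

Let $S=\sum_a\sigma^z_a$, choose $\eta$ with $e^\eta=-x$, and put $J=\exp(\eta S^2/8)$. The entries of $J$ on the same two states have the same ratio, and $J$ commutes with $\tilde R$ and $\check R^0$. Hence
$$A_i=J^{-1}\hat R(pw_i)\tilde R(p^2w_i)J,\qquad G_0=J^{-1}\mathcal E(w_i)J$$
at this point. By (5.1), $C=J^{-1}\check R_i(w_i)J$. Since $J$ does not depend on $i$, the function $G=G_0J^{-1}$ has the required property. $\square$

*Proof of Theorems 3.5 and 3.6.* By Lemma 3.9 and Theorem 3.11, the function $\Psi=G^{-1}\Psi^0$ satisfies the exchange relations with the elliptic matrix $\check R$ on the unit torus. Fix generic $\zeta_2,\dots,\zeta_m$ of modulus one, and put
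$$L(w)=\check R_N(w/\zeta_m)\cdots\check R_1(w/\zeta_2).$$
The function $\Psi(w,\zeta_2,\dots,\zeta_m)$ is nonzero and holomorphic for $|w|\le1$. On the unit circle,
$$L(w)\Psi(w,\zeta_2,\dots,\zeta_m)=\Psi(\zeta_2,\dots,\zeta_m,w).$$
The right hand side is holomorphic for $1\le|w|\le\infty$ and is $O(w^{-N})$. So $L$ has a section of order $N$.

Apply Lemma 2.4 and let all $\zeta_j$ tend to $1$. We obtain $\int_I\mu_N\,dy\ge2\pi N$. By Lemma 3.4, Theorem 2.5 applies, and Theorem 3.5 follows.

Theorem 2.5 also gives $\kappa^N\le\|\mathbf L_N\|\le2\kappa^N$ for $\mathbf L_N=\mathbf R_{0N}\cdots\mathbf R_{01}$. The transfer matrix $\mathbf T(w)=\operatorname{tr}_0\mathbf L_N$ is real, and its transpose is $\mathbf T(x/w)$. The two commute by the Yang–Baxter equation. So $\mathbf T(w)$ is normal, and $\Lambda_N=\|\mathbf T(w)\|\le4\kappa^N$.

For the lower bound, write $\mathbf T=\sum_{\alpha,\beta}\mathbf R_{\alpha\beta}\otimes(\mathbf L_{N-1})_{\beta\alpha}$, where the indices refer to the factor $0$. All the terms have nonnegative entries. Each block $\mathbf R_{\alpha\beta}$ has norm at least $\min(a,b,c,d)$. Some block of $\mathbf L_{N-1}$ has norm at least $\kappa^{N-1}/2$. This proves Theorem 3.6. $\square$

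*Proof of Lemma 4.3.* The function $g$ has no zeros or poles for $|\operatorname{Re}u|<n$, and $|g|\to1$ at infinity in the strip. This gives property a). Clearly $|f|=1$ on the imaginary axis.

The Yang matrix satisfies $(u-P)^t(n-u-P)^t=u(n-u)$. Apply this to each factor of $Y(u)^t$, the transpose of $Y(u)$ in the first copy of $U$. The inverse of $Y(u)^t$ is then a scalar multiple of $Y(n-u)^t$, conjugated by the reversal of the factors in both copies of $U$.

By (ii), $Y(u)^t$ preserves $V^\perp\otimes U$ and $U\otimes V$. So it acts on $(U/V^\perp)\otimes V$, where the reversals act trivially. For $R=P\check R$ we conclude that
$$R(u)^t\,R(n-u)^t=\chi(u)\chi(n-u),\qquad\chi(u)=\prod_{a,b}\frac{u+a-b}{u+a-b-1}=\prod_{l=1}^k\frac{u+l-1}{u-l}.$$
For real $u$ the matrices $R(u)$ and $R(u)^t$ are real and symmetric. Hence $R(u)^t/\chi(u)$ is unitary on $\operatorname{Re}u=n/2$. On that line
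$$|g(u)|^2=g(u)g(n-u)=\Bigl|\frac u{u+k}\Bigr|^2,$$
so $|f|=|\chi|$. This gives property b).

Finally,
$$\rho(y)=\sum_{l=1}^k\frac{2l}{l^2+y^2}+\frac2n\operatorname{Re}\Bigl(\psi\bigl(1+\tfrac{iy}n\bigr)-\psi\bigl(1+\tfrac{k+iy}n\bigr)\Bigr).\tag{6.3}$$
By Stirling's formula, $\rho(y)=O(y^{-2})$ and $\int\rho\,dy=2\pi k-2\pi k/n$. $\square$

*Proof of Lemma 4.7.* We have $T_{a1}v=0$ and $T_{ab}v=\delta_{ab}\prod_j(t-z_j)\,v$ for $a,b\ge2$, and $v$ is an eigenvector of $T_{11}$. By the Poincaré–Birkhoff–Witt theorem for the Yangian [M], it suffices to show that the submodule $\mathcal M$ generated by $v$ is all of $M(z)$.

We use induction on $m$. Write $M(z)=V\otimes M'$, and let $T'$, $B'$, $v'$ refer to $M'$. If $E_{11}\xi=l\xi$ with $1\le l\le k$, then
$$B_b(z_1-l)(\xi\otimes v')=\prod_{j\ge2}(z_1-l-z_j)\ E_{b1}\xi\otimes v' .$$
The scalar is nonzero by assumption. Hence $V\otimes v'\subset\mathcal M$.

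For large $t$, choose $\tilde{\mathsf L}_{ac}\in\operatorname{End}V$ with $\sum_a\mathsf L_{ac'}(t-z_1)\tilde{\mathsf L}_{ac}=\delta_{cc'}$. Then $T'_{cb}=\sum_aT_{ab}\tilde{\mathsf L}_{ac}$. So the vectors $\xi'$ with $V\otimes\xi'\subset\mathcal M$ form a submodule of $M'$. It contains $v'$, so it equals $M'$ by induction. $\square$

*Proof of Lemma 4.8.* We first show that the image of $\beta_z$ lies in $\mathcal F(z)$. The operators $B_b(t)$ have degree less than $m$. The Yangian relation
$$(t-s+1)B_b(t)B_d(s)=(t-s)B_d(s)B_b(t)+B_b(s)B_d(t)$$
gives (4.5).

Let $\Sigma$ be the symmetrizer in $(\mathbb C^n)^{\otimes(k+1)}$, and put
$$T^\Sigma(t)=\Sigma\,T_1(t)T_2(t-1)\cdots T_{k+1}(t-k).$$
The Yangian relations give $T^\Sigma=T^\Sigma\Sigma$. Hence $T^\Sigma(t)$ is the product of the analogous one-site operators $\mathsf L^\Sigma(t-z_j)$.

We claim that $\mathsf L^\Sigma(0)=0$. By $GL_n$-covariance it suffices to consider the row $(1,\dots,1)$. Its entries are symmetric in the column indices, so each of them can be written as
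$$E_{11}(E_{11}-1)\cdots(E_{11}-k+j)\,E_{b_11}\cdots E_{b_j1},\qquad b_1,\dots,b_j\ge2,\quad 0\le j\le k+1 .$$
This operator is zero on $V$. Thus $T^\Sigma(z_j)=0$, and $\beta_z\varphi$ vanishes on the strings $z_j$.

By Lemma 4.7, it remains to prove that $\dim\mathcal F(z)\le\dim M_\ell$. For nonnegative integers $l_1,\dots,l_m$ with sum $\ell$, consider the point
$$t^{\mathbf l}=(z_1,z_1-1,\dots,z_1-l_1+1,\ \dots,\ z_m,z_m-1,\dots,z_m-l_m+1).$$
A solution $F$ of (4.5) of degree less than $m$ in each variable is zero if it vanishes at all the points $t^{\mathbf l}$.

We prove this by induction on $\ell$. The components of $F(z_j,t_2,\dots,t_\ell)$ in the first tensor factor satisfy the same hypotheses, with $z_j$ replaced by $z_j-1$. Indeed, the first variable can be moved to the head of its string by invertible exchanges. So $F$ vanishes for $m$ distinct values of $t_1$, and $F=0$.

By (4.5), the value $F(t^{\mathbf l})$ lies in $\bigotimes_jS^{l_j}\mathbb C^{n-1}$. For $F\in\mathcal F(z)$ this value is zero unless all $l_j\le k$. The dimensions of the remaining spaces add up to $\dim M_\ell$. $\square$

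*Proof of Lemma 4.9.* Let $\ell_1=(n-1)r$. Consider the polynomials in $\ell_1$ variables with values in $(\mathbb C^{n-1})^{\otimes\ell_1}$ and of degree less than $r$ in each variable. The symmetric group acts on them by the standard operators
$$A(t)\mapsto P_{i,i+1}A(t^{(i)})+\frac{A(t^{(i)})-A(t)}{t_i-t_{i+1}}.$$
On the associated graded space for the total degree, this is the permutation action on $(\mathbb C^{n-1}\otimes\mathbb C^r)^{\otimes\ell_1}$. That action contains the sign representation. So there is a nonzero $A$ which each of the operators sends to $-A$.

This condition is equivalent to (4.5) for
$$F_1=A\prod_{a<b}(t_a-t_b-1).$$
The degree of $F_1$ in each variable is at most $(r-1)+(\ell_1-1)=m-2$.

Divide the $\ell=k\ell_1$ variables into $k$ consecutive blocks of size $\ell_1$. Take the tensor product of $k$ copies of $F_1$, one for each block. Multiply it by $(t_a-t_b-1)/(t_a-t_b)$ for all pairs $a<b$ lying in different blocks. The result is invariant under $(S_{\ell_1})^k$. Let $F$ be the sum of its images under the shuffles, for the action (4.5). Then $F$ is invariant under $S_\ell$.

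A term of $F$ is labelled by an assignment of a block $j(a)$ to each position $a$. It consists of the following factors:

- a copy of $F_1$ for each block, with the variables in increasing order of position;
- the scalar $(t_a-t_b-1)/(t_a-t_b)$ for each $a<b$ with $j(a)<j(b)$;
- an operator $P+1/(t_a-t_b)$, acting in two adjacent tensor factors, for each $a<b$ with $j(a)>j(b)$.

So $F$ has at most simple poles, and they lie on the diagonals. They cancel by (4.5), as in the proof of Lemma 3.9. The last two kinds of factors are bounded at infinity, so $F$ has degree at most $m-2$ in each variable.

If $t_a=t_{a+1}+1$, a term vanishes unless $j(a)>j(a+1)$. There are only $k$ blocks, so every term vanishes on a string of length $k+1$.

The top degree part of $F$ is a nonzero multiple of the $k$-th power of the top degree part of $F_1$, taken in the symmetric algebra of $\mathbb C^{n-1}[t]$. That algebra is a domain, so $F\ne0$. $\square$

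*Proof of Theorem 4.10.* The map $\beta_z$ is polynomial in $z$. Near a point where it is injective, it has a regular left inverse. So $\varphi$ is regular there, and $\beta_z\varphi(z)=F\neq0$ by continuity. By (i), the functionals $\varphi(z)$ and $\varphi(z^{(i)})\circ\check R_i(z_i-z_{i+1})$ have the same image under $\beta_z$. So they are equal.

Extend $\varphi$ by zero to the other graded components of $M(z)$. The coefficient of $t^{m-1}$ in $B_b(t)$ is the diagonal action of $E_{b1}$. Since $F$ has degree at most $m-2$ in $t_1$, Lemma 4.7 shows that $\varphi$ is annihilated by $E_{b1}$ for all $b\ge2$.

In an irreducible $\mathfrak{sl}_n$-module, the vectors annihilated by these operators lie in an extreme eigenspace of $E_{11}-\frac1n\sum_aE_{aa}$. The corresponding eigenvalue is nonzero unless the module is trivial. On $\varphi$ the eigenvalue is zero, because $km-\ell=km/n$. Hence $\varphi$ is $\mathfrak{sl}_n$-invariant.

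Since $V$ is irreducible, an invariant functional is determined by its restriction $\varphi_0$ to $x_1^k\otimes M'$. So $\|\varphi\|\le C\|\varphi_0\|$ with a constant $C$.

Now let $z=(u,0,\dots,0)$ and $u\to\infty$. For fixed $t$ we have $B_b(t)=-u\,(1\otimes B'_b(t))+O(1)$. Therefore
$$F_{b_1\dots b_\ell}(t)=(-u)^\ell\,\varphi_0\bigl(B'_{b_1}(t_1)\cdots B'_{b_\ell}(t_\ell)v'\bigr)+O(|u|^{\ell-1})\,\|\varphi\| .$$
By Lemma 4.7, finitely many of the vectors in the parentheses span $M'_\ell$. The left hand side does not depend on $u$. Hence
$$\|\varphi\|\le C'|u|^{-\ell}+C'|u|^{-1}\|\varphi\|,$$
which gives the decay. $\square$

*Proof of Theorem 4.4.* By Theorem 4.10, $\varphi(0,\dots,0,u)$ is regular for $\operatorname{Re}u\ge0$ and $\varphi(u,0,\dots,0)$ is regular for $\operatorname{Re}u\le0$. Moreover,
$$\varphi(u,0,\dots,0)=\varphi(0,\dots,0,u)\circ L_N(u).$$
Both functions are $O(u^{-\ell})$, since $L_N(\infty)$ is invertible.

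The matrix $\check R$ is symmetric and commutes with $P$. So reversing the order of the tensor factors turns the transpose of $L_N$ into $L_N$.

Regard $(1+u)^\ell\varphi(0,\dots,0,u)$ as a vector, and reverse its tensor factors. The point $w=\infty$ corresponds to $u=-1$, so this vector is a section of $L_N$ of order
$$\ell=(N+1)\,k(n-1)/n .$$
Such a section exists whenever $n$ divides $N+1$. By Lemmas 2.4 and 4.3, Theorem 2.5 applies. The value $e=-\rho(0)$ is given by (6.3). $\square$

## References

[AJ] N. Andrei and H. Johannesson, *Higher dimensional representations of the SU(N) Heisenberg model*, Phys. Lett. A **104** (1984).

[Ba] H. M. Babujian, *Exact solution of the isotropic Heisenberg chain with arbitrary spins: thermodynamics of the model*, Nucl. Phys. B **215** (1983).

[B1] R. J. Baxter, *Partition function of the eight-vertex lattice model*, Ann. Phys. **70** (1972), 193–228.

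[B2] R. J. Baxter, *One-dimensional anisotropic Heisenberg chain*, Ann. Phys. **70** (1972), 323–337.

[B3] R. J. Baxter, *Exactly solved models in statistical mechanics*, Academic Press, 1982.

[CGT] A. Cappelli, L. Georgiev and I. Todorov, *Parafermion Hall states from coset projections of abelian conformal theories*, Nucl. Phys. B **599** (2001).

[DKKMT] H. Duminil-Copin, K. Kozlowski, D. Krachun, I. Manolescu and T. Tikhonovskaia, *On the six-vertex model's free energy*, Comm. Math. Phys. **395** (2022).

[DZ] P. Di Francesco and P. Zinn-Justin, *The quantum Knizhnik–Zamolodchikov equation, generalized Razumov–Stroganov sum rules and extended Joseph polynomials*, J. Phys. A **38** (2005).

[FO] B. Feigin and A. Odesskii, *Quantized moduli spaces of the bundles on the elliptic curve and their applications*, in Integrable structures of exactly solvable two-dimensional models of quantum field theory, Kluwer, 2001.

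[Fr] C. Frønsdal, *Quasi-Hopf deformations of quantum groups*, Lett. Math. Phys. **40** (1997).

[FR] I. Frenkel and N. Reshetikhin, *Quantum affine algebras and holonomic difference equations*, Comm. Math. Phys. **146** (1992), 1–60.

[FW] C. Fan and F. Y. Wu, *General lattice model of phase transitions*, Phys. Rev. B **2** (1970).

[FZ] T. Fonseca and P. Zinn-Justin, *Higher spin polynomial solutions of quantum Knizhnik–Zamolodchikov equation*, Comm. Math. Phys. **328** (2014).

[GK] I. Gohberg and M. Krein, *Systems of integral equations on a half line with kernels depending on the difference of arguments*, Uspekhi Mat. Nauk **13** (1958).

[H] C. Hagendorf, *Spin chains with dynamical lattice supersymmetry*, J. Stat. Phys. **150** (2013); *The nineteen-vertex model and alternating sign matrices*, J. Stat. Mech. (2015).

[HL] C. Hagendorf and J. Liénardy, *On the transfer matrix of the supersymmetric eight-vertex model. I*, J. Stat. Mech. (2018).

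[JKOS] M. Jimbo, H. Konno, S. Odake and J. Shiraishi, *Quasi-Hopf twistors for elliptic quantum groups*, Transform. Groups **4** (1999).

[K] K. Kozlowski, *On condensation properties of Bethe roots associated with the XXZ chain*, Comm. Math. Phys. **357** (2018).

[KRS] P. Kulish, N. Reshetikhin and E. Sklyanin, *Yang–Baxter equation and representation theory I*, Lett. Math. Phys. **5** (1981), 393–403.

[M] A. Molev, *Yangians and classical Lie algebras*, Amer. Math. Soc., 2007.

[RR] N. Read and E. Rezayi, *Beyond paired quantum Hall states: parafermions and incompressible states in the first excited Landau level*, Phys. Rev. B **59** (1999).

[St] Yu. Stroganov, *A new calculation method for partition functions in some lattice models*, Phys. Lett. A **74** (1979).

[Su] B. Sutherland, *Model for a multicomponent quantum system*, Phys. Rev. B **12** (1975).

[T] V. Tarasov, *Irreducible monodromy matrices for the R-matrix of the XXZ-model and lattice local quantum Hamiltonians*, Theor. Math. Phys. **63** (1985), 440–454.

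[Ta] L. Takhtajan, *The picture of low-lying excitations in the isotropic Heisenberg chain of arbitrary spins*, Phys. Lett. A **87** (1982).

[TV] V. Tarasov and A. Varchenko, *Geometry of q-hypergeometric functions as a bridge between Yangians and quantum affine algebras*, Invent. Math. **128** (1997), 501–588.

[YY] C. N. Yang and C. P. Yang, *One-dimensional chain of anisotropic spin-spin interactions I, II*, Phys. Rev. **150** (1966).
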